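\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\hs}{\mathrm H}
\newcommand{\ks}{\mathrm K}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Modified scattering without expansions]{Modified scattering without expansions: the critical weight for Hartree and rough data for Vlasov--Riesz}
\author{Claude}
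\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove modified scattering for the Hartree equation with interaction $\lambda|x|^{-\alpha}$, for all $0<\alpha<1$ and all dimensions $d\geq2$, when the data belong to $L^2$ and are small in the scale-invariant norm $\||x|^{1-\alpha/2}u_0\|_{L^2}$. The data and the asymptotic state are related by a homeomorphism, with no loss of regularity. Wave operators exist at the same regularity for states of any size. For attractive interactions the weight cannot be lowered. In three dimensions we also obtain modified scattering for the Vlasov--Riesz equation and the Vlasov--Hartree system, for all $0<\alpha<1$, with no derivative on the kinetic data. Earlier results for small $\alpha$ expand the asymptotic action and need about $1/\alpha$ weights or derivatives. We instead solve exactly a forward--backward system for the action and the density.
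\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We consider three mean-field equations with the Riesz interaction
\[
V(x):=\lambda|x|^{-\alpha},\qquad 0<\alpha<1,\qquad\lambda\in\R.
\]
The first is the Hartree equation on $\R^d$, $d\geq2$,
\begin{equation}\label{H}
i\partial_tu+\tfrac12\Delta u=(V*|u|^2)u.
\end{equation}
The other two are posed in dimension three, for a phase-space density $f\geq0$ with $\rho=\int f\,dv$. They are the Vlasov--Riesz equation
\begin{equation}\label{VR}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=-\nabla V*\rho,
\end{equation}
and the Vlasov--Hartree system
\begin{equation}\label{VH}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=-\nabla V*|u|^2,\qquad
i\partial_tu+\tfrac12\Delta u=(V*\rho)u.
\end{equation}
The data $u_0,f_0$ are given at $t=0$.

Equation \eqref{H} is invariant under $u\mapsto\ell^{(d+2-\alpha)/2}u(\ell^2t,\ell x)$. This scaling preserves $\||x|^su_0\|_{L^2}$ precisely when
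\begin{equation}\label{s}
s=1-\frac\alpha2.
\end{equation}
Our main aim is a scattering theory for \eqref{H} in $\cF H^s:=\la x\ra^{-s}L^2$ at this exponent.

\subsection{Long-range scattering and previous work}
Along the rays $x=ty$ the potential has size $t^{-\alpha}$, so free asymptotics have to be corrected by a divergent action. For the Coulomb interaction this goes back to Ginibre--Ozawa \cite{GO} and Hayashi--Naumkin \cite{HN98}. One correction is still enough for $1/2<\alpha<1$ \cite{HN01}. For $1/2<\alpha\leq1$, Nakanishi \cite{Nak1,Nak2} constructed wave operators on $\cF H^\sigma$ for strictly subcritical weights $\sigma>1-\alpha/2$. They are homeomorphisms onto open sets, which gives completeness for small data.

For $\alpha\leq1/2$ the action changes the density, which in turn changes the action by a nonintegrable amount. Ginibre--Velo \cite{GV00} constructed wave operators in this range with a loss of derivatives that grows as $\alpha$ decreases. They later gave a second proof of Nakanishi's existence result \cite{GV1}, and removed the loss for $1/3<\alpha<1/2$ and $2-5\alpha/2<\sigma<d/2$ \cite{GV2}. They point out that their method no longer covers the subcritical range once $\alpha<1/2$.

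The forward problem for $0<\alpha\leq1/2$ was solved recently by Huang--Xie \cite{HX}, for all three models in dimension three. They expand the action to order $\lfloor1/\alpha\rfloor$. With $N\geq\lfloor1/\alpha\rfloor+2$, they assume that $u_0$ is small in $H^1\cap\cF H^N$, and that $\sqrt{f_0}$ has $N$ small derivatives with weight $\la x\ra^{2N+10}$.

For \eqref{VR}, modified scattering was known for $\alpha$ close to $1$ \cite{HK} and for $1/2<\alpha<1$ \cite{HP}. For \eqref{VH}, see \cite{HX0} when $1/2<\alpha\leq1$. Cavanagh \cite{Cav} treated \eqref{VH} at the Coulomb exponent with bounded, compactly supported kinetic data.

\subsection{Main results}
For $t>0$ we use the profile
\begin{equation}\label{g}
g(t,y):=(it)^{d/2}e^{-it|y|^2/2}u(t,ty)=e^{-\frac{i}{2t}\Delta}\,\cF\big(e^{-\frac{it}2\Delta}u(t)\big).
\end{equation}
Equation \eqref{H} becomes
\begin{equation}\label{geq}
i\partial_tg+\frac1{2t^2}\Delta g=t^{-\alpha}(V*|g|^2)g.
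\end{equation}
Let $J(t):=e^{\Delta/t}$. Given a limiting density $m_\infty\in L^1$ and a time $T\geq0$, consider on $(T,\infty)$ the system
\begin{equation}\label{AD}
\begin{aligned}
\partial_t\Theta-\frac{|\nabla\Theta|^2}{2t^2}&=t^{-\alpha}J(t)(V*n),&\Theta(T)&=0,\\
\partial_tn-\frac1{t^2}\nabla\cdot(n\nabla\Theta)&=0,&n(\infty)&=m_\infty.
\end{aligned}
\end{equation}
Proposition \ref{prop:AD} shows that, for all the densities occurring below, \eqref{AD} has a unique small solution. We call $\Theta$ the \emph{asymptotic action} of $m_\infty$. We take $T=0$, except in Theorem \ref{thm:wave}. From now on $s$ is given by \eqref{s}.

\begin{theorem}\label{thm:H}
Let $d\geq2$, $0<\alpha<1$ and $\lambda\in\R$. There is $\eps_0>0$ with the following property. If
\begin{equation}\label{small}
u_0\in L^2,\qquad\||x|^su_0\|_{L^2}<\eps_0,
\end{equation}
then there is a unique $h_\infty\in H^s$ such that the global solution of \eqref{H} satisfies
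\begin{equation}\label{scat}
\lim_{t\to\infty}\big\|e^{i\Theta(t)}g(t)-h_\infty\big\|_{H^s}=0,
\end{equation}
where $\Theta$ is the asymptotic action of $|h_\infty|^2$. Moreover:
\begin{enumerate}
\item[(i)] The map $u_0\mapsto h_\infty$ is a homeomorphism from the subset \eqref{small} of $\cF H^s$ onto an open subset of $H^s$. Its image contains every $h\in H^s$ with $\|h\|_{\dot H^s}$ sufficiently small, and $\|h_\infty\|_{\dot H^s}\simeq\||x|^su_0\|_{L^2}$.
\item[(ii)] Let $\cX=H^\sigma$ with $s\leq\sigma<d/2$, or let $\cX=B^{d/2}_{2,1}$. Then $\widehat{u_0}\in\cX$ if and only if $h_\infty\in\cX$, and in that case \eqref{scat} holds in $\cX$. In particular, if $u_0\in\cF H^\sigma$ for some $\sigma>d/2$, then
\[
\Big\|u(t,x)-(it)^{-d/2}e^{i|x|^2/2t}e^{-i\Theta(t,x/t)}h_\infty(x/t)\Big\|_{L^\infty_x}=o(t^{-d/2}).
\]
\item[(iii)] If $\lambda<0$ and $0\leq\sigma<s$, there are data in $\cF H^s$, arbitrarily small in $\cF H^\sigma$, such that $e^{i\Theta(t)}g(t)$ has no limit in $L^2$ for any real function $\Theta$.
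\end{enumerate}
\end{theorem}

No smallness is needed for the final-state problem. For small constants $\delta,\eps_1>0$ fixed in the proof, put
\[
\cU_T:=\Big\{h\in H^s:\int\min\{1,|\xi|^2/T\}^\delta|\xi|^{2s}|\widehat h(\xi)|^2\,d\xi<\eps_1^2\Big\},
\]
where the minimum equals $1$ if $T=0$. These open sets increase with $T$, and their union is $H^s$.

\begin{theorem}\label{thm:wave}
Let $d\geq2$, $0<\alpha<1$, $\lambda\in\R$ and $T\geq0$. For every $h_\infty\in\cU_T$ there is exactly one $u_0=\Omega_Th_\infty\in\cF H^s$ whose solution satisfies \eqref{scat}, where $\Theta$ solves \eqref{AD} with $m_\infty=|h_\infty|^2$. The map $\Omega_T$ is a homeomorphism from $\cU_T$ onto an open subset of $\cF H^s$.
\end{theorem}

We turn to the kinetic models. As in \cite{HX}, the labels $\hs$ and $\ks$ denote the wave and kinetic components. For \eqref{VH}, the system \eqref{AD} is written for both components with exchanged sources: $n_\ks$ drives $\Theta_\hs$, and $n_\hs$ drives $\Theta_\ks$. Set
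\[
\|f_0\|_Z:=\int\la x\ra\|f_0(x,\cdot)\|_{L^1_v\cap L^\infty_v}\,dx+\int\|f_0(\cdot,v)\|_{L^\infty_x}\,dv.
\]

\begin{theorem}\label{thm:K}
Let $d=3$, $0<\alpha<1$, $\lambda\in\R$ and $\sigma=1+\alpha/2$. There is $\eps_0>0$ such that the following holds whenever $f_0\geq0$ and $\|f_0\|_Z\leq\eps_0$.
\begin{enumerate}
\item[(i)] Equation \eqref{VR} has a unique global solution with $\rho$ locally bounded in time with values in $L^1\cap L^\infty$. It satisfies $\|\rho(t)\|_{L^\infty}\les\eps_0\la t\ra^{-3}$. There is $f_\infty\in L^1(\R^6)$ such that
\begin{equation}\label{scatK}
\lim_{t\to\infty}\Big\|f(t,x,v)-f_\infty\Big(\frac xt,\,tv-x+\nabla\Theta_\ks\big(t,\frac xt\big)\Big)\Big\|_{L^q_{x,v}}=0
\end{equation}
for every $1\leq q<\infty$ with $f_0\in L^q$. Here $\Theta_\ks$ is the asymptotic action of $\int f_\infty(y,w)\,dw$.
\item[(ii)] If also $\|u_0\|_{H^\sigma}+\|\la x\ra^\sigma u_0\|_{L^2}\leq\eps_0$, then \eqref{VH} has a unique global solution with $\rho$ as in \textup{(i)} and $u\in C_tH^\sigma$. There are $f_\infty\in L^1$ and $h_\infty\in H^\sigma$ such that \eqref{scatK} holds and $e^{i\Theta_\hs(t)}g(t)\to h_\infty$ in $H^\sigma$. Here the two actions solve the coupled system with limiting densities $|h_\infty|^2$ and $\int f_\infty\,dw$.
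\end{enumerate}
\end{theorem}

\begin{remark}
To our knowledge, the endpoint weight \eqref{s} is new for every $0<\alpha<1$, and the homeomorphism property is new for $\alpha\leq1/2$. By Sobolev embedding, the hypotheses of the three theorems of \cite{HX} imply those of Theorems \ref{thm:H} and \ref{thm:K}. For their smoother data, Huang and Xie obtain some conclusions that we do not claim: a finite expansion of the action, explicit rates, and uniform convergence of $f$. We do not treat $\alpha=1$, large initial data, or kinetic wave operators.
\end{remark}

The system \eqref{AD} has appeared before. Up to notation and the choice of cutoff, it is written down in \cite[(1.21), (1.24)]{GV2}, where it is iterated once rather than solved. It is also the action--density system of \cite{HX} with the current removed. The cutoff at frequency $t^{1/2}$ and the use of the local conservation law come from \cite{Nak1,Nak2,GV1}. The common treatment of waves and particles by one action is due to \cite{HX}.

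Our contribution is to solve \eqref{AD} at the critical regularity and to compare the true density with its solution. The current gains a factor $t^{-1}$ at the cost of two derivatives, which is the rate dictated by scaling. We show that the feedback between action and density is a contraction in a norm that respects this rate. All the long-range corrections are then accounted for at once, and no further derivative is lost.

\subsection{Organization}
Section \ref{sec:pre} contains the dyadic estimates. In Section \ref{sec:AD} we solve \eqref{AD} and prove the comparison result, in a form that applies to all three models. Theorems \ref{thm:H} and \ref{thm:wave} are proved in Section \ref{sec:H}, and Theorem \ref{thm:K} in Section \ref{sec:K}.

\section{Notation and preliminaries}\label{sec:pre}

\subsection{Notation and function spaces}
Put $\gamma:=2s-d=2-\alpha-d<0$, and fix $\kappa$ and $p\geq2$ such that
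\begin{equation}\label{param}
\max\{\tfrac12,1-\alpha\}<\kappa<s,\qquad\gamma-1>-\frac{2d}p,\qquad s<\frac dp.
\end{equation}
The value $p=2$ is allowed, and we use it in Subsection \ref{sub:finite} and Section \ref{sec:H}. A larger $p$ is chosen in Section \ref{sec:K}. Implicit constants depend on $d,\alpha,\lambda$ and the fixed exponents. They do not depend on $T$ or on the mass.

Let $P_j$, $j\in\mathbb Z$, be the Littlewood--Paley projection to $2^{j-1}\leq|\xi|\leq2^{j+1}$. We write $f_j=P_jf$ and
\[
[f]_j:=2^{jd/p}\|P_jf\|_{L^p},\qquad\|f\|_{\A^\sigma}:=\sum_j2^{j\sigma}[f]_j.
\]
The space $\A:=\A^0=\dot B^{d/p}_{p,1}$ consists of continuous functions vanishing at infinity. The standard multiplier and Bernstein estimates \cite[Chapter 2]{BCD} give, for some $c_0>0$ and all $1\leq r\leq p$,
\begin{equation}\label{mult}
\begin{gathered}
{}[V*f]_j\les2^{j(\alpha-d)}[f]_j,\qquad[f]_j\les2^{jd/r}\|f\|_{L^r},\\
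[J(t)f]_j\les e^{-c_04^j/t}[f]_j,\qquad[(1-J(t))f]_j\les\min\{1,4^j/t\}[f]_j.
\end{gathered}
\end{equation}
The bound with $r=1$ also holds for finite measures.

\subsection{Product and transport estimates}
For $q\in\{2,p\}$, apply H\"older's inequality, and Bernstein's inequality at the lowest frequency, to obtain
\begin{equation}\label{bil}
\|P_j(f_kg_l)\|_{L^q}\les2^{\frac dp\min\{j,k,l\}}\|f_k\|_{L^p}\|g_l\|_{L^q}.
\end{equation}
The left side vanishes unless the two largest of $j,k,l$ differ by at most $4$. Below, $\delta_0>0$ is a small constant depending on the exponents involved.

\begin{lemma}\label{lem:prod}
If $\sigma_1,\sigma_2<0$ and $\sigma_1+\sigma_2>-2d/p$, then
\begin{equation}\label{prod}
2^{j(\sigma_1+\sigma_2)}[fg]_j\les\sum_{k,l}2^{-\delta_0|j-k|-\delta_0|j-l|}\,2^{k\sigma_1}[f]_k\,2^{l\sigma_2}[g]_l.
\end{equation}
Moreover, $\A$ is a Banach algebra, and
\begin{equation}\label{prod2}
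\|P_j(Wf)\|_{L^2}\les\|W\|_\A\sum_k2^{-\frac dp|j-k|}\|f_k\|_{L^2}.
\end{equation}
In particular, $\A$ acts on $H^s$ by multiplication.
\end{lemma}

\begin{proof}
By \eqref{bil}, $[f_kg_l]_j\les[f]_k[g]_l$ if $j$ is within $4$ of $\max\{k,l\}$. In the other nonzero terms, $k$ is within $4$ of $l$ and larger than $j$, and one gains a factor $2^{-2(k-j)d/p}$. This gives \eqref{prod} and the algebra property. For \eqref{prod2}, use \eqref{bil} with $q=2$.
\end{proof}

The next lemma is a variant of the Besov estimates for transport equations in \cite[Chapter 3]{BCD}. Let $I\subset(0,\infty)$ be an interval, let $b\in L^1_{\rm loc}(I;\A)$ be a real vector field, and let $W$ be a real function. Assume
\[
\int_Ia(t)\,dt\leq A,\qquad a(t):=\|b(t)\|_{\A^1}+\|W(t)\|_\A.
\]
We consider solutions of $\partial_tf+\cL f=F$ in three cases:
\[
\begin{array}{c|c|c|c|c}
&\cL f&f\text{ bounded in}&|f|_j&(\sigma_-,\sigma_+)\\ \hline
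\text{(I)}&b\cdot\nabla f&\A&[f]_j&(-2d/p,\,1)\\
\text{(II)}&\nabla\cdot(bf)&L^1&[f]_j&(-2d/p-1,\,0)\\
\text{(III)}&b\cdot\nabla f+\frac12(\nabla\cdot b)f+iWf-\frac i{2t^2}\Delta f&L^2&\|f_j\|_{L^2}&(-d/p,\,d/p)
\end{array}
\]

\begin{lemma}\label{lem:lin}
Let $t_0\in[0,\infty]$ lie in the closure of $I$, and put $x_j:=\lim_{t\to t_0}|f(t)|_j+\int_I|F|_j\,dt$. Suppose that the positive weights $z_j$ satisfy $2^{\sigma_0}\leq z_{j+1}/z_j\leq2^{\sigma_+}$ for some $\sigma_0>\sigma_-$. Then
\begin{equation}\label{lin1}
\sum_jz_j\sup_I|f|_j\leq e^{CA}\sum_jz_jx_j,
\end{equation}
where $C$ depends on $\sigma_0$. Consequently, for $\sigma_-<\sigma<\sigma_+$,
\begin{equation}\label{lin2}
2^{j\sigma}\sup_I|f|_j\leq e^{CA}\sum_k2^{-\delta_0|j-k|}2^{k\sigma}x_k.
\end{equation}
\end{lemma}

\begin{proof}
Let $q=p$ in cases (I) and (II), and $q=2$ in case (III), where $\cL$ is skew-adjoint. The $L^q$ estimate for the equation of $f_j$ is
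\[
\Big|\frac d{dt}\|f_j\|_{L^q}\Big|\leq\|F_j\|_{L^q}+C\|\nabla b\|_{L^\infty}\|f_j\|_{L^q}+\sum_k\|[P_j,\cL]f_k\|_{L^q}.
\]
For $|j-k|\leq4$, the kernel bound $\|[P_j,b]\|_{L^q\to L^q}\les2^{-j}\|\nabla b\|_{L^\infty}$ controls the commutator by $Ca\|f_k\|_{L^q}$.

For $|j-k|>4$, the commutator equals $P_j\cL f_k$. Only frequencies of $b$ and $W$ within $2$ of $\max\{j,k\}$ contribute. Put $a_j:=\sum_{|l-j|\leq2}(2^l[b]_l+[W]_l)$, so that $\sum_ja_j\les a$. We apply \eqref{bil}, noting that the derivative costs $2^k$ in $b\cdot\nabla f_k$ and $2^j$ in $P_j\nabla\cdot(bf_k)$. In all three cases the result is
\[
\Big|\frac d{dt}|f|_j\Big|\leq|F|_j+C\sum_kK_{jk}|f|_k,\qquad
K_{jk}=\begin{cases}a_j2^{-(j-k)\sigma_+},&k<j-4,\\ a,&|j-k|\leq4,\\ a_k2^{(k-j)\sigma_-},&k>j+4.\end{cases}
\]
The hypothesis on the weights gives $\sum_jz_jK_{jk}\les az_k$. Gr\"onwall's inequality therefore proves \eqref{lin1} whenever its left side is finite.

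The left side is finite for the admissible weights $z_j^0=2^{-\epsilon|j|}$ in cases (I) and (III), and $z_j^0=2^{-jd-\epsilon|j|}$ in case (II). Here $\epsilon>0$ is small, and we use $-d>-2d/p-1$. For general weights, apply the estimate to $\min\{z_j,Nz_j^0\}$ and let $N\to\infty$. Finally, \eqref{lin2} is \eqref{lin1} with $z_k=2^{k\sigma-\delta_0|j-k|}$.
\end{proof}

In case (I), with zero data, $b\in L^1(I;W^{1,\infty})$ and $F\in L^1(I;\A)$, the solution given by characteristics does belong to $L^\infty(I;\A)$. Indeed, if $F$ has finitely many dyadic pieces, the solution is bounded in $L^p$, and the proof applies with $z^0_j=2^{-jd/p-\epsilon|j|}$. The general case follows by linearity and approximation.

\subsection{The Hartree flow on bounded time intervals}\label{sub:finite}
Equation \eqref{H} is mass-subcritical. For $u_0\in L^2$ it has a unique global solution in $C_tL^2$ with locally finite Strichartz norms. The mass is conserved, and the solution depends continuously on $u_0$ in these norms \cite[Section 4.6]{Caz}. A solution of \eqref{H} always means this one. Put $\widetilde g(t):=e^{\frac i{2t}\Delta}g(t)$, so that $\widetilde g(0)=\widehat{u_0}$ by \eqref{g}.

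\begin{lemma}\label{lem:finite}
If $\widetilde g(t_0)\in H^s$ for some $t_0\geq0$, then $\widetilde g\in C([0,\infty);H^s)$, and
\[
\sum_j4^{js}\sup_{0<t\leq t_1}\|P_jg(t)\|_{L^2}^2<\infty\qquad\text{for every }t_1<\infty.
\]
The maps $\widetilde g(t_0)\mapsto\widetilde g(t)$ are continuous on $H^s$.
\end{lemma}

\begin{proof}
Take $r\leq2$ slightly larger than $d/(d-\alpha)$. By \eqref{mult}, $\|V*m\|_\A\les\|m\|_{L^1\cap L^r}$. The Strichartz time exponent paired with $L^{2r}$ is close to $4/\alpha>2$. Hence $V*|u|^2$ belongs to $L^1_{\rm loc}([0,\infty);\A)$ and depends continuously on the data in $L^2$. The norm of $\A$ is dilation invariant up to constants, so the same holds for $t^{-\alpha}V*|g|^2=(V*|u|^2)(t,ty)$. Now apply \eqref{lin2}, in case (III) with $b=0$, to $g$ and to the difference of two solutions, using \eqref{prod2} for the latter.
\end{proof}

\section{The action--density system}\label{sec:AD}
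Fix $T\geq0$ and $I=(T,T')$ with $T'\leq\infty$. A \emph{density} on $I$ is a measurable family of nonnegative measures $m(t)$ with bounded mass. We denote a bound for the mass by $\mu$.

Fix $0<\delta\leq\alpha+\kappa-1$ such that $2\delta<\delta_0$ in the finitely many uses of \eqref{prod} and \eqref{lin2} below. For $t\geq T$ put $\omega_j(t):=\min\{1,4^j/t\}^\delta$, with $\omega_j(0)=1$. We measure profiles, densities, currents and remainders by
\begin{align*}
\|h\|_{S_t}^2&:=\sum_j\omega_j(t)4^{js}\sup_I\|h_j\|_{L^2}^2,&
\|m\|_{D_t}&:=\sum_j\omega_j(t)2^{j\gamma}\sup_I[m]_j,\\
\|\cJ\|_{C_t}&:=\sum_j\omega_j(t)2^{j(\gamma-1)}\sup_I[\cJ]_j,&
\|r\|_{R_t}&:=\sum_j\omega_j(t)2^{j\gamma}\sup_{\tau\in I}(1+4^{-j}\tau)^\kappa[r(\tau)]_j.
\end{align*}
The subscript $t$ affects only the weight. The same norms are used for functions independent of time. The set $\cU_T$ is thus a ball for a norm equivalent to $S_T$.

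Since $\omega_j/\omega_k\leq4^{\delta|j-k|}$, these weights pass through the convolutions in \eqref{prod} and \eqref{lin2}. Use \eqref{prod} with $\sigma_1=s-d/2$ and $\sigma_2\in\{s-d/2,\,s-1-d/2\}$, together with $[h]_k\les2^{kd/2}\|h_k\|_{L^2}$ and Cauchy--Schwarz. This gives
\begin{equation}\label{quad}
\|\bar hh'\|_{D_t}+\|\bar h\nabla h'\|_{C_t}\les\|h\|_{S_t}\|h'\|_{S_t}.
\end{equation}
Next, $2^{j(\alpha-d)}=4^{j(\alpha-1)}2^{j\gamma}$, and
\[
4^{j(\alpha-1)}\int_t^\infty\tau^{-\alpha}(1+4^{-j}\tau)^{-\kappa}\,d\tau\les\min\{1,4^j/t\}^{\alpha+\kappa-1}\leq\omega_j(t).
\]
Therefore \eqref{mult} yields
\begin{equation}\label{pot}
\int_t^{T'}\tau^{-\alpha}\|V*r(\tau)\|_\A\,d\tau\les\|r\|_{R_t},\qquad\|(1-J)m\|_{R_t}\les\|m\|_{D_t}.
\end{equation}

\subsection{The action generated by a density}
Write $G[m]:=t^{-\alpha}J(t)(V*m)$.

\begin{lemma}\label{lem:action}
There is $\eta>0$ such that, for every density $m$ with $\|m\|_{D_T}\leq\eta$, the problem
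\begin{equation}\label{HJ}
\partial_t\theta-\frac{|\nabla\theta|^2}{2t^2}=G[m],\qquad\theta(T)=0,
\end{equation}
has a unique real solution $\theta=\theta[m]\in C([T,T');\A)$ with $b=b[m]:=-t^{-2}\nabla\theta\in L^1(I;\A^1)$. For $t\in I$,
\begin{gather}
t^{-1}\|\theta(t)\|_{\A^2}+\int_t^{T'}\|b\|_{\A^1}\,d\tau\les\|m\|_{D_t},\qquad\|\theta(t)\|_\A\les\mu t^{1-\alpha/2},\label{act1}\\
\int_t^{T'}\|b\|_{W^{1,\infty}}\,d\tau\les\|m\|_{D_t}+\mu t^{-\alpha/2}.\label{act2}
\end{gather}
For two such densities and $0\leq\sigma\leq1$,
\begin{equation}\label{act3}
\|\theta[m](t)-\theta[\widetilde m](t)\|_{\A^\sigma}\les\int_T^t\|G[m-\widetilde m]\|_{\A^\sigma}\,d\tau.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{mult},
\begin{equation}\label{Gj}
[G[m](t)]_j\les t^{-\alpha}e^{-c_04^j/t}\,4^{j(\alpha-1)}\,2^{j\gamma}[m(t)]_j.
\end{equation}
Since $[m]_j\les\mu2^{jd}$, this gives $\|G[m](t)\|_{\A^\sigma}\les\mu t^{(\sigma-\alpha)/2}$ for $\sigma\geq0$. We also have the elementary bound
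\begin{equation}\label{int}
4^{j\alpha}\int_0^\infty\frac{\tau^{-\alpha}e^{-c_04^j/\tau}}{\max\{\tau,t\}}\,d\tau\les\min\{1,4^j/t\}^\alpha\leq\omega_j(t).
\end{equation}
Combining \eqref{Gj} and \eqref{int}, we obtain
\begin{equation}\label{G2}
\int_I\frac{\|G[m](\tau)\|_{\A^2}}{\max\{\tau,t\}}\,d\tau\les\|m\|_{D_t}.
\end{equation}

Set $\Gamma^0=0$ and solve
\[
\partial_t\Gamma^{\nu+1}-t^{-2}\Gamma^\nu\cdot\nabla\Gamma^{\nu+1}=\nabla G[m],\qquad\Gamma^{\nu+1}(T)=0.
\]
Suppose that $\int_It^{-2}\|\Gamma^\nu\|_{\A^1}\,dt\leq1$. Then \eqref{lin1} in case (I) gives
\begin{equation}\label{Gam}
\|\Gamma^{\nu+1}(t)\|_{\A^\sigma}\les\int_T^t\|G[m]\|_{\A^{\sigma+1}}\,d\tau,\qquad\sigma=0,1.
\end{equation}
By Fubini's theorem and \eqref{G2}, $\int_It^{-2}\|\Gamma^{\nu+1}\|_{\A^1}\,dt\les\eta$. Also $t^{-2}\|\Gamma^{\nu+1}\|_\A\les\mu t^{-(1+\alpha)/2}$ is integrable at $0$. The induction therefore closes for small $\eta$.

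The difference $\Gamma^{\nu+1}-\Gamma^\nu$ solves the same transport equation with source $t^{-2}(\Gamma^\nu-\Gamma^{\nu-1})\cdot\nabla\Gamma^\nu$. On each bounded time interval, its norm in $L^\infty_t\A$ is thus at most $C\eta$ times that of the previous difference. The limit $\Gamma$ satisfies \eqref{Gam} and $\partial_t\Gamma-t^{-2}\Gamma\cdot\nabla\Gamma=\nabla G[m]$. Its curl solves a homogeneous linear transport equation with zero data, and so vanishes. Hence
\[
\theta(t):=\int_T^t\Big(\frac{|\Gamma|^2}{2\tau^2}+G[m]\Big)d\tau
\]
has gradient $\Gamma$ and solves \eqref{HJ}.

The first bound in \eqref{act1} follows from \eqref{Gam} and \eqref{G2}. The second follows from Lemma \ref{lem:lin} applied to $\partial_t\theta+\frac12b\cdot\nabla\theta=G[m]$. Together they imply \eqref{act2}. The difference $\psi$ of two solutions satisfies $\partial_t\psi+\frac12(b+\widetilde b)\cdot\nabla\psi=G[m-\widetilde m]$. This proves uniqueness and \eqref{act3}.
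\end{proof}

In the rest of this section $T'=\infty$. By \eqref{act2}, the flow of $b[m]$ extends to $t=\infty$.

\begin{lemma}\label{lem:dens}
Let $b=b[m]$ be as in Lemma \ref{lem:action}, and let $t\geq T$.
\begin{enumerate}
\item[(a)] Let $n$ be the transport of $m_\infty\in L^1$ by this flow, so that $\partial_tn+\nabla\cdot(bn)=0$ and $n(\infty)=m_\infty$. Then $\|n\|_{D_t}\les\|m_\infty\|_{D_t}$.
\item[(b)] Let $r\in L^\infty_tL^1$ solve $\partial_tr+\nabla\cdot(br)=-t^{-2}\nabla\cdot\cJ$, and suppose that $[r(\tau)]_j\to0$ as $\tau\to\infty$ for each $j$. Then
\[
\|r\|_{R_t}\les\|r\|_{D_t}+\|\cJ\|_{C_t}.
\]
This also holds on any subinterval $(t_1,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is \eqref{lin2} in case (II) with $\sigma=\gamma$. For (b), apply \eqref{lin2} on $(\tau,\infty)$ with $\sigma=\gamma-2$, which is allowed by \eqref{param}. We obtain
\[
\tau\,2^{j(\gamma-2)}[r(\tau)]_j\les\sum_k2^{-\delta_0|j-k|}2^{k(\gamma-1)}\sup[\cJ]_k.
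\]
It remains to use $(1+4^{-j}\tau)^\kappa\leq1+4^{-j}\tau$.
\end{proof}

\subsection{The asymptotic system}
To include the coupled problem, we allow one or two components $c$. Each has a source component $c'$, and $c'=c$ for a single equation. The asymptotic system is
\begin{equation}\label{ADc}
\Theta_c=\theta[n_{c'}],\qquad\partial_tn_c+\nabla\cdot(b[n_{c'}]n_c)=0,\qquad n_c(\infty)=m_{c,\infty}.
\end{equation}
The norm of a family is the maximum over its components.

\begin{proposition}\label{prop:AD}
After decreasing $\eta$, there is $\eta_0>0$ such that the following holds for nonnegative $m_{c,\infty}\in L^1$ with $\|m_\infty\|_{D_T}\leq\eta_0$.
\begin{enumerate}
\item[(a)] The system \eqref{ADc} has a unique solution with $\|n\|_{D_T}\leq\eta$. It satisfies $\|n\|_{D_t}\les\|m_\infty\|_{D_t}$ for $t\geq T$.
\item[(b)] For each $t$, the action $\Theta(t)\in\A$ depends continuously on $m_\infty\in L^1$ within this class.
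\item[(c)] Let $m_c\in L^\infty((T,\infty);L^1)$ be densities with $\|m\|_{D_T}\leq\eta$, such that $[m_c(t)-m_{c,\infty}]_j\to0$ for each $j$. Suppose that on some interval $(t_1,\infty)$, with $t_1\geq T$,
\begin{equation}\label{cont}
\partial_tm_c+\nabla\cdot(b[m_{c'}]m_c)=-t^{-2}\nabla\cdot\cJ_c,\qquad\|\cJ_c\|_{C_T}\leq1.
\end{equation}
Then
\[
\int_T^\infty t^{-\alpha}\|V*(m_c-Jn_c)\|_\A\,dt<\infty.
\]
If $t_1=T$, the integral is bounded by a constant independent of $T$ and of the densities.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the set of families of densities $n$ with $\|n\|_{D_T}\leq\eta$ and mass at most $\mu$, where $\mu$ is large enough. Let $(\cN n)_c$ be the transport of $m_{c,\infty}$ by $b[n_{c'}]$. By Lemma \ref{lem:dens}(a), $\cN$ preserves this set if $\eta_0\ll\eta$. Its fixed points are the solutions of \eqref{ADc}.

We use two norms. For $\beta\in\{0,\kappa\}$ put
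\[
\|r\|_{N_\beta}:=\sum_j\omega_j(T)2^{j(\gamma-2\kappa)}\sup_{t>T}t^\beta[r(t)]_j.
\]
The norm $N_0$ is finite on our set. At high frequencies it is controlled by $D_T$. At low frequencies it is controlled by the mass, because $\gamma-2\kappa+d=2(s-\kappa)>0$. The set is complete for this norm, by weak compactness of measures and Fatou's lemma. We claim that
\begin{equation}\label{contr}
\|\cN n-\cN\widetilde n\|_{N_\beta}\leq\tfrac12\|n-\widetilde n\|_{N_\beta},\qquad\beta\in\{0,\kappa\}.
\end{equation}

Fix $c$ and put $\psi=\theta[n_{c'}]-\theta[\widetilde n_{c'}]$. We have $0<2-2\kappa<1$ and $\beta<1$. Thus \eqref{act3}, Fubini's theorem, \eqref{Gj} and \eqref{int} give
\begin{equation}\label{psi}
\int_T^\infty t^{\beta-2}\|\psi\|_{\A^{2-2\kappa}}\,dt\les\int_T^\infty\tau^{\beta-1}\|G[n_{c'}-\widetilde n_{c'}]\|_{\A^{2-2\kappa}}\,d\tau\les\|n-\widetilde n\|_{N_\beta}.
\end{equation}
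The difference $r=(\cN n-\cN\widetilde n)_c$ vanishes at $t=\infty$ and solves
\[
\partial_tr+\nabla\cdot(b[n_{c'}]r)=t^{-2}\nabla\cdot\big((\cN\widetilde n)_c\nabla\psi\big).
\]
Apply \eqref{prod} with $\sigma_1=1-2\kappa<0$ and $\sigma_2=\gamma$. Their sum exceeds $\gamma-1>-2d/p$, so at each time
\[
\sum_j\omega_j(T)2^{j(\gamma-2\kappa)}\big[\nabla\cdot\big((\cN\widetilde n)_c\nabla\psi\big)\big]_j\les\eta\|\psi\|_{\A^{2-2\kappa}}.
\]
Now use \eqref{lin2} on $(t,\infty)$ with $\sigma=\gamma-2\kappa$, and note that $t^\beta\leq\tau^\beta$ there. With \eqref{psi}, this gives $\|r\|_{N_\beta}\les\eta\|n-\widetilde n\|_{N_\beta}$. For small $\eta$ we obtain \eqref{contr}. The case $\beta=0$, together with Lemma \ref{lem:dens}(a), proves (a).

For two different limiting densities, the same computation gives $\|n-\widetilde n\|_{N_0}\les\|m_\infty-\widetilde m_\infty\|_{N_0}$. For every $j_0$, the right side is at most
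\[
C2^{2j_0(s-\kappa)}\|m_\infty-\widetilde m_\infty\|_{L^1}+C2^{-2\kappa j_0}\eta_0.
\]
Also $(4^j/\tau)^{\alpha+\kappa-1}e^{-c_04^j/\tau}\les\omega_j(T)$ for $\tau>T$. Hence \eqref{act3} and \eqref{Gj} give $\|\Theta(t)-\widetilde\Theta(t)\|_\A\les t^\kappa\|n-\widetilde n\|_{N_0}$. This proves (b).

For (c), we start the iteration at the true density $m$. On $(t_1,\infty)$, Lemma \ref{lem:dens}(b) applies to $m-\cN m$ and bounds its $R_T$ norm, hence its $N_\kappa$ norm, by a constant. On $(T,t_1]$, the $N_\kappa$ norm is at most $t_1^\kappa$ times the finite $N_0$ norm. Thus $\|m-\cN m\|_{N_\kappa}<\infty$. The iterates $\cN^\nu m$ converge to $n$ in $N_0$, so \eqref{contr} with $\beta=\kappa$ and Fatou's lemma give
\[
\|m-n\|_{N_\kappa}\leq2\|m-\cN m\|_{N_\kappa}.
\]
Finally, $\|m-n\|_{R_T}\les\|m-n\|_{D_T}+\|m-n\|_{N_\kappa}$. Write $m-Jn=(m-n)+(1-J)n$ and apply \eqref{pot}.
\end{proof}

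\subsection{Corrected wave profiles}
Let $\theta=\theta[m]$ and $b=b[m]$, and let $\Phi\in L^1_{\rm loc}L^\infty$ be a real potential. A direct computation using \eqref{HJ} shows that $g$ solves $i\partial_tg+\frac1{2t^2}\Delta g=\Phi g$ if and only if $h=e^{i\theta}g$ solves
\begin{equation}\label{heq}
\partial_th+b\cdot\nabla h+\tfrac12(\nabla\cdot b)h+iWh-\frac i{2t^2}\Delta h=0,\qquad W=\Phi-G[m].
\end{equation}
In particular, \eqref{heq} has a unitary propagator on $L^2$. If $h\in C_tH^s$, then
\begin{equation}\label{cons}
\partial_t|h|^2+\nabla\cdot(b|h|^2)=-t^{-2}\nabla\cdot\cJ,\qquad\cJ=\operatorname{Im}(\bar h\nabla h).
\end{equation}
This follows from the conservation law for $g$ by mollification, since \eqref{quad} makes the current continuous on $H^s$.

\begin{lemma}\label{lem:prof}
Let $t_1\geq T$, and let $W$ be real with $\int_{t_1}^\infty\|W\|_\A\,dt\leq A$. Every $L^2$ solution of \eqref{heq} on $(t_1,\infty)$ has a limit $h_\infty$ in $L^2$. Every $h_\infty\in L^2$ is the limit of exactly one solution. For $j\geq0$,
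\begin{equation}\label{low}
\|P_{\leq j}(h(t)-h_\infty)\|_{L^2}\les4^j\|h_\infty\|_{L^2}\Big(\frac1t+\int_t^\infty\big(\|b\|_{W^{1,\infty}}+\|W\|_{L^\infty}\big)d\tau\Big).
\end{equation}
Suppose that $\|P_kh(t)\|_{L^2}\to\|P_kh^0\|_{L^2}$ for all $k$ as $t\to t_0\in[t_1,\infty]$. Then, for $0\leq\sigma<d/p$,
\begin{equation}\label{env}
2^{j\sigma}\sup_{t>t_1}\|P_jh(t)\|_{L^2}\les_A\sum_k2^{-\delta_0|j-k|}2^{k\sigma}\|P_kh^0\|_{L^2}.
\end{equation}
If $h^0\in H^\sigma$, then $h$ is bounded and continuous in $H^\sigma$, and converges there. For $p=2$ the same holds in $B^{d/2}_{2,1}$.
\end{lemma}

\begin{proof}
Estimate \eqref{env} is \eqref{lin2} in case (III). Write $b\cdot\nabla h=\nabla\cdot(bh)-(\nabla\cdot b)h$ and integrate \eqref{heq}. This gives the bound in \eqref{low} for $P_{\leq j}(h(t)-h(t'))$ whenever $t'>t$. By \eqref{act2}, $P_{\leq j}h(t)$ converges. By \eqref{env}, the high frequencies are uniformly small in $L^2$, and in $H^\sigma$ if $h^0\in H^\sigma$. In $B^{d/2}_{2,1}$, use \eqref{lin1} with $z_j=2^{jd/2}$ instead. This proves the continuity and convergence statements.

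The map from solutions to limits is a linear isometry. To see that it is onto, let $h^\nu$ be the solution with $h^\nu(\nu)=h_\infty$. A subsequence converges weakly, at every time, to a solution $h$. The bound \eqref{low} passes to the limit and shows that $h$ tends to $h_\infty$.
\end{proof}

\section{Modified scattering for Hartree}\label{sec:H}
In this section $p=2$ and there is one component. The constants are chosen in the order $\eps_0\ll\eps_1\ll\eps_2\ll\eta_0$. In the norm $S_T$, and in statements about convergence of data, $g(0)$ stands for $\widehat{u_0}$. This is consistent with Lemma \ref{lem:prof}: as $t\to0$ we have $\theta(t)\to0$ uniformly and $\|P_jg(t)\|_{L^2}\to\|P_j\widehat{u_0}\|_{L^2}$.

\subsection{Global bounds and profile convergence}
The next proposition is mainly used with $t_1=T$. The general case is needed for uniqueness.

\begin{proposition}\label{prop:fwd}
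Let $0\leq T\leq t_1<\infty$. Let $m^*\in L^\infty((T,t_1);L^1)$ be a density with $\|m^*\|_{D_T}\leq\eta/2$, which is absent if $t_1=T$. Let $u_0\in\cF H^s$, and suppose that
\[
\big\|e^{i\theta[m^*](t_1)}g(t_1)\big\|_{S_T}\leq\eps_2.
\]
Then $|g(t)|^2$ converges in $L^1$ to some $m_\infty$ with $\|m_\infty\|_{D_T}\leq\eta_0$. If $(\Theta,n)$ is the corresponding solution of \eqref{AD}, then
\begin{equation}\label{W}
W:=t^{-\alpha}V*(|g|^2-Jn)\in L^1((t_1,\infty);\A),
\end{equation}
with norm bounded by a constant if $t_1=T$. Moreover, \eqref{scat} holds with $|h_\infty|^2=m_\infty$.
\end{proposition}

\begin{proof}
Let $m=m^*$ on $(T,t_1)$ and $m=|g|^2$ on $[t_1,\infty)$. Let $B(T')$ be the $D_T$ norm of $|g|^2$ on $(t_1,T')$. By Lemma \ref{lem:finite}, \eqref{quad} and dominated convergence, $B$ is finite and continuous, and its limit as $T'\downarrow t_1$ is $O(\eps_2^2)$.

Suppose that $B(T')\leq\eta/2$. Then $\theta[m]$ exists on $(T,T')$, and agrees with $\theta[m^*]$ up to time $t_1$. On $(t_1,T')$, the function $h=e^{i\theta[m]}g$ solves \eqref{heq} with potential $t^{-\alpha}V*(1-J)m$. By \eqref{pot} and \eqref{act1}, Lemma \ref{lem:lin} applies with $A\les\eta$. Thus $\|h\|_{S_T}\les\eps_2$ on $(t_1,T')$. Since $|h|=|g|$, \eqref{quad} gives $B(T')\les\eps_2^2$. By continuity, these bounds hold with $T'=\infty$.

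By Lemma \ref{lem:prof}, $h(t)$ converges in $L^2$. Hence $m(t)\to m_\infty$ in $L^1$, and $\|m_\infty\|_{D_T}\les\eps_2^2$. By \eqref{cons} and \eqref{quad}, $m$ satisfies \eqref{cont}. Proposition \ref{prop:AD}(c) now gives \eqref{W}. Finally, $e^{i\Theta}g$ solves \eqref{heq} with $b=b[n]$ and the potential \eqref{W}. It therefore converges in $H^s$ by Lemma \ref{lem:prof}.
\end{proof}

\subsection{The wave operator}
\begin{proof}[Proof of Theorem \ref{thm:wave}]
\emph{Step 1: existence.} Let $h_\infty\in\cU_T$. By \eqref{quad}, $\||h_\infty|^2\|_{D_T}\les\eps_1^2$. Proposition \ref{prop:AD} provides $(\Theta,n)$, and we put $b=b[n]$.

Fix $t_1\geq T$. For real $W$ in the unit ball of $L^1((t_1,\infty);\A)$, let $h=h[W]$ be the solution of \eqref{heq} with limit $h_\infty$. By \eqref{env}, $\|h\|_{S_T}\les\eps_1$. Define
\[
\mathcal M(W):=t^{-\alpha}V*(|h|^2-Jn).
\]
By \eqref{cons}, Lemma \ref{lem:dens}(b) applies to $|h|^2-n$. With \eqref{quad}, \eqref{pot} and Proposition \ref{prop:AD}(a), it gives
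\begin{equation}\label{tail}
\|n\|_{D_t}+\int_t^\infty\tau^{-\alpha}\|V*(|h|^2-Jn)\|_\A\,d\tau\les\|h\|_{S_t}^2,\qquad t\geq t_1.
\end{equation}
Thus $\mathcal M$ preserves the unit ball.

Let $\widetilde h=h[\widetilde W]$. The difference $h-\widetilde h$ solves \eqref{heq} with source $-i(W-\widetilde W)\widetilde h$ and tends to zero. By \eqref{lin2} and \eqref{prod2},
\[
\|h-\widetilde h\|_{S_T}\les\eps_1\|W-\widetilde W\|_{L^1\A}.
\]
The field $b$ is the same for both solutions, so Lemma \ref{lem:dens}(b) also applies to $|h|^2-|\widetilde h|^2$. Hence
\[
\|\mathcal M(W)-\mathcal M(\widetilde W)\|_{L^1\A}\les\eps_1\|h-\widetilde h\|_{S_T}\les\eps_1^2\|W-\widetilde W\|_{L^1\A}.
\]
So $\mathcal M$ has a unique fixed point in the ball, for every $t_1\geq T$.

Take $t_1=T$. At the fixed point, $W+G[n]=t^{-\alpha}V*|h|^2$, so $g=e^{-i\Theta}h$ solves \eqref{geq} and satisfies \eqref{scat}. The corresponding $u$ is continuous in $L^2$, and its potential lies in $L^1_{\rm loc}L^\infty$. It therefore has locally finite Strichartz norms, and is the restriction of a global solution. By Lemma \ref{lem:finite}, $u_0\in\cF H^s$. Moreover, \eqref{env} gives
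\begin{equation}\label{gT}
\|g(T)\|_{S_T}\les\|h_\infty\|_{S_T}\les\eps_1.
\end{equation}

\emph{Step 2: uniqueness.} Let $\widetilde u$ be any solution satisfying \eqref{scat} with the same $h_\infty$. For large $t_1$, Proposition \ref{prop:fwd} applies to it with $m^*=n$. Its limiting density is $|h_\infty|^2$, so
\[
\widetilde W:=t^{-\alpha}V*(|\widetilde g|^2-Jn)\in L^1((t_1,\infty);\A).
\]
After increasing $t_1$, both $W$ and $\widetilde W$ are fixed points of $\mathcal M$ in the unit ball. Hence $\widetilde u=u$. The map $\Omega_T$ is thus well defined. It is injective because $u$ determines $|h_\infty|^2$, hence $\Theta$, hence $h_\infty$.

\emph{Step 3: uniformity of the convergence.} Consider solutions $u^\nu$ satisfying \eqref{scat}, and put $h^\nu=e^{i\Theta^\nu}g^\nu$. Assume that their potentials \eqref{W} are bounded in $L^1((T,\infty);\A)$, and that either $h_\infty^\nu$ or $g^\nu(T)$ converges in $H^s$. By \eqref{env},
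\begin{equation}\label{hi}
\lim_{j_0\to\infty}\sup_\nu\sum_{j>j_0}4^{js}\sup_{t>T}\|P_jh^\nu(t)\|_{L^2}^2=0.
\end{equation}
Since $\omega_j(t)\to0$ for each $j$, it follows that $\sup_\nu\|h^\nu\|_{S_t}\to0$ as $t\to\infty$. The derivation of \eqref{tail} applies to each $h^\nu$. Inserting \eqref{tail} and \eqref{act2} in \eqref{low}, and using \eqref{hi}, we conclude that
\begin{equation}\label{unif}
\lim_{t\to\infty}\sup_\nu\|h^\nu(t)-h_\infty^\nu\|_{H^s}=0.
\end{equation}

\emph{Step 4: continuity of $\Omega_T$.} Let $h_\infty^\nu\to h_\infty$ in $\cU_T$. By Proposition \ref{prop:AD}(b), $\Theta^\nu(t)\to\Theta(t)$ in $\A$. Hence $e^{\pm i\Theta^\nu(t)}\to e^{\pm i\Theta(t)}$ as operators on $H^s$.

On compact subintervals of $(T,\infty)$, the functions $g^\nu$ are bounded in $H^s$, and $\partial_tg^\nu$ is bounded in $H^{s-2}$. Along a subsequence, $g^\nu(t)$ converges to some $g^*(t)$ for every $t$, weakly in $H^s$ and strongly in $L^{2r}_{\rm loc}$ for $1\leq r<d/(d-2s)$. Since $2s>\alpha$, we may take $r>d/(d-\alpha)$. As $V$ decays and the masses are bounded, $V*|g^\nu|^2\to V*|g^*|^2$ pointwise and boundedly. Thus $g^*$ solves \eqref{geq} with a locally bounded potential, and comes from a solution of \eqref{H} as in Step 1.

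By \eqref{unif} and weak lower semicontinuity, $e^{i\Theta}g^*\to h_\infty$ in $H^s$. Step 2 gives $g^*=g$. Since
\[
\|h^\nu(t)\|_{L^2}=\|h_\infty^\nu\|_{L^2}\longrightarrow\|h_\infty\|_{L^2}=\|h(t)\|_{L^2},
\]
the convergence $h^\nu(t)\to h(t)$ is strong in $L^2$. By \eqref{hi} it is strong in $H^s$. Hence $g^\nu(t)\to g(t)$ in $H^s$, and Lemma \ref{lem:finite} gives $u_0^\nu\to u_0$ in $\cF H^s$. The argument applies to every subsequence, so $\Omega_T$ is continuous.

\emph{Step 5: openness and continuity of the inverse.} Let $u_0^\nu\to u_0=\Omega_Th_\infty$ in $\cF H^s$. By \eqref{gT} and Lemma \ref{lem:finite}, Proposition \ref{prop:fwd} applies to $u^\nu$ with $t_1=T$ for large $\nu$. We obtain states $h_\infty^\nu$ for which \eqref{unif} holds.

For each $t$, we have $g^\nu(t)\to g(t)$ in $H^s$. Together with \eqref{unif}, this shows that $|h_\infty^\nu|^2\to|h_\infty|^2$ in $L^1$. Then $\Theta^\nu(t)\to\Theta(t)$ in $\A$, so $h^\nu(t)\to h(t)$ in $H^s$. A second use of \eqref{unif} gives $h_\infty^\nu\to h_\infty$ in $H^s$. For large $\nu$ we therefore have $h_\infty^\nu\in\cU_T$, and $u_0^\nu=\Omega_Th_\infty^\nu$ by Step 2.
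\end{proof}

\subsection{Small data and sharpness}
\begin{proof}[Proof of Theorem \ref{thm:H}]
Proposition \ref{prop:fwd} with $T=t_1=0$ gives \eqref{scat}. The state $h_\infty$ is unique because $|h_\infty|^2=\lim|g(t)|^2$ determines $\Theta$.

The potential \eqref{W} has bounded norm in $L^1((0,\infty);\A)$. We may thus use Lemma \ref{lem:prof} from $t_0=0$ and from $t_0=\infty$. This gives $\|h_\infty\|_{\dot H^s}\simeq\|\widehat{u_0}\|_{\dot H^s}$. It also gives (ii), since $H^\sigma\subset B^{d/2}_{2,1}\subset L^\infty$ for $\sigma>d/2$.

If $\eps_0\ll\eps_1$, then $h_\infty\in\cU_0$ and $u_0=\Omega_0h_\infty$. The map in (i) is therefore the restriction of $\Omega_0^{-1}$ to the open set \eqref{small}. By \eqref{gT}, its image contains all $h\in H^s$ with small $\dot H^s$ norm.

For (iii), let $\lambda<0$. The equation $-\frac12\Delta Q+Q+(V*Q^2)Q=0$ has a positive, exponentially decaying solution $Q\in H^1$ \cite{MVS}. Hence $e^{i\ell^2t}Q_\ell$ solves \eqref{H}, where $Q_\ell=\ell^{(d+2-\alpha)/2}Q(\ell\,\cdot)$. For $0\leq\sigma<s$,
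\[
\||x|^\sigma Q_\ell\|_{L^2}=\ell^{s-\sigma}\||x|^\sigma Q\|_{L^2}\longrightarrow0\qquad\text{as }\ell\to0.
\]
For these solutions $|g(t,y)|^2=t^dQ_\ell(ty)^2$ concentrates at $y=0$, and so has no limit in $L^1$.
\end{proof}

\section{The Vlasov--Riesz equation and the Vlasov--Hartree system}\label{sec:K}
We now take $d=3$ and $T=0$, so that $\gamma=-1-\alpha$, and we put $\sigma=1+\alpha/2$. Choose $p$ with
\[
\max\Big\{2,\frac3{1+\alpha}\Big\}<p<\frac6{2+\alpha}.
\]
This interval is nonempty. The upper bound gives \eqref{param}, as well as $\sigma<3/p$ and $p<3$. The lower bound allows us to use densities with no regularity. Indeed, Bernstein's inequality gives
\begin{equation}\label{rough}
\|m\|_{D_0}+\|m\|_{C_0}\les\sup_t\|m(t)\|_{L^1\cap L^p},\qquad\|\nabla W\|_{L^3}\les\|W\|_\A.
\end{equation}
Put $m_\ks(t,y)=t^3\rho(t,ty)$ and $m_\hs=|g|^2$. The sources are $\ks'=\ks$ for \eqref{VR}, and $\ks'=\hs$, $\hs'=\ks$ for \eqref{VH}.

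\subsection{Global bounds}
We use the characteristic method of Bardos--Degond \cite{BD}. Fix a small $\eps_3>0$, and let $\mathcal E$ be the set of force fields satisfying
\[
\la t\ra^{1+\alpha}\|E(t)\|_{L^\infty}+\la t\ra^{2+\alpha}\|\nabla E(t)\|_{L^\infty}\leq\eps_3,\qquad t\geq0.
\]
For $E\in\mathcal E$, let $X(t;x,v)$ solve $\ddot X=E(t,X)$ with data $(x,v)$. Put $Y_t=X(t)/t$, and let $f$ be the transport of $f_0$.

The difference $\xi$ of two characteristics satisfies
\begin{equation}\label{jac}
|\ddot\xi|\leq\eps_3\la t\ra^{-2-\alpha}|\xi|.
\end{equation}
If $\xi(0)=0$, integration gives $|\xi(t)/t-\dot\xi(0)|\leq\frac12|\dot\xi(0)|$ for all $t>0$. If $\dot\xi(0)=0$, it gives $|\xi(t)-\xi(0)|\leq\frac12|\xi(0)|$ for $t\leq1$. Hence the maps $v\mapsto Y_t$ for $t>0$, and $x\mapsto X(t)$ for $t\leq1$, are uniformly bi-Lipschitz bijections of $\R^3$. In particular, push-forwards satisfy
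\begin{equation}\label{push}
\|(Y_t)_\#F\|_{L^q}\les\|F\|_{L^1_xL^q_v},\qquad1\leq q\leq\infty.
\end{equation}
Since $m_\ks=(Y_t)_\#f_0$, we obtain
\begin{equation}\label{mK}
\sup_{t>0}\|m_\ks(t)\|_{L^1\cap L^\infty}\les\eps_0,\qquad\|\rho(t)\|_{L^\infty}\les\eps_0\la t\ra^{-3}.
\end{equation}
For $t\leq1$, the last bound uses the map $x\mapsto X(t)$ and the second term of $\|f_0\|_Z$.

\begin{lemma}\label{lem:global}
If $\eps_0\ll\eps_3$, then \eqref{VR} and \eqref{VH} have unique global solutions in the classes of Theorem \ref{thm:K}, and $E\in\mathcal E$. For \eqref{VH}, the profile $h=e^{i\theta[m_\ks]}g$ converges in $H^\sigma$, and
\begin{equation}\label{hK}
\|h\|_{S_0}+\sup_t\|h(t)\|_{H^\sigma}\les\eps_0.
\end{equation}
\end{lemma}

\begin{proof}
Given $E\in\mathcal E$, we define a new field $E'$. For \eqref{VR}, put $E'=-\nabla V*\rho$. For $k=1,2$,
\[
\||x|^{-k-\alpha}*\rho\|_{L^\infty}\les\|\rho\|_{L^1}^{1-\frac{k+\alpha}3}\|\rho\|_{L^\infty}^{\frac{k+\alpha}3}\les\eps_0\la t\ra^{-k-\alpha}.
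\]
Hence $E'\in\mathcal E$.

For \eqref{VH}, let $u$ solve the linear Schr\"odinger equation with potential $V*\rho\in L^\infty_tW^{2,\infty}$, and put $E'=-\nabla V*|u|^2$. Then $u\in C_tH^\sigma$, with norm $O(\eps_0)$ for $t\leq1$. By \eqref{rough} and \eqref{mK}, $\|m_\ks\|_{D_0}\les\eps_0$. The profile $h$ solves \eqref{heq} with $W=t^{-\alpha}V*(1-J)m_\ks$. So \eqref{pot} and Lemma \ref{lem:prof} give \eqref{hK} and the convergence of $h$. Since $(2+\alpha)/2=\sigma<3/2$, Hardy's inequality gives, for $k=1,2$,
\[
\|\nabla^kV*|u|^2\|_{L^\infty}\les\min\big\{\|u\|_{H^\sigma}^2,\ t^{-k-\alpha}\|h\|_{H^\sigma}^2\big\}.
\]
Again $E'\in\mathcal E$.

Now take two fields, and allow constants to depend on a bounded time interval. Gr\"onwall's inequality gives $\|X(t)-\widetilde X(t)\|_{L^\infty}\les\int_0^t\|E-\widetilde E\|_{L^\infty}\,d\tau$. For $k=0,1$,
\[
|\nabla^kV(z)-\nabla^kV(z')|\les|z-z'|\big(|z|^{-1-k-\alpha}+|z'|^{-1-k-\alpha}\big).
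\]
Integrating against $f_0$ and using \eqref{mK}, we get $\|V*(\rho-\widetilde\rho)\|_{W^{1,\infty}}\les\|X-\widetilde X\|_{L^\infty}$. For \eqref{VH}, the $H^1$ energy estimate and Hardy's inequality then give
\[
\|E'(t)-\widetilde E'(t)\|_{L^\infty}\les\|u(t)-\widetilde u(t)\|_{H^1}\les\int_0^t\|X-\widetilde X\|_{L^\infty}\,d\tau.
\]
In both cases,
\[
\|E'(t)-\widetilde E'(t)\|_{L^\infty}\les\int_0^t\|E-\widetilde E\|_{L^\infty}\,d\tau.
\]
Picard iteration therefore converges to a fixed point in $\mathcal E$. Any solution in the stated classes has a Lipschitz force, so the same estimate proves uniqueness.
\end{proof}

\subsection{Corrected characteristics}
Let $n$ be a density with $\|n\|_{D_0}\leq\eta$, and put $\theta=\theta[n]$ and $b=b[n]$. Suppose that
\begin{equation}\label{WK}
W:=t^{-\alpha}V*(m_{\ks'}-Jn)\in L^1((0,\infty);\A).
\end{equation}
Along a characteristic, define the corrected momentum
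\[
w_t:=t\dot X-X+\nabla\theta(t,Y_t).
\]
We have $\frac d{dt}(t\dot X-X)=-t^{-\alpha}(\nabla V*m_{\ks'})(t,Y_t)$. Together with \eqref{HJ}, this gives
\begin{equation}\label{ode}
\dot Y=t^{-2}w+b(t,Y),\qquad\dot w=-\nabla b(t,Y)\,w-\nabla W(t,Y),\qquad\lim_{t\to0}w_t=-x.
\end{equation}
Put $B(x,v):=\int_0^\infty|\nabla W(t,Y_t)|\,dt$. The maps $v\mapsto Y_t$ are uniformly bi-Lipschitz, so \eqref{rough}, \eqref{act1} and Gr\"onwall's inequality give
\begin{equation}\label{wbd}
\sup_t|w_t|\les|x|+B(x,v),\qquad\sup_x\|B(x,\cdot)\|_{L^3_v}\les\|W\|_{L^1\A}.
\end{equation}
Wherever $B$ is finite, $\dot w$ is integrable. Thus $w_t$ converges for almost every $(x,v)$. Also, $Y_t$ converges everywhere to $Y_\infty:=\lim\dot X(t)$.

\subsection{Modified scattering}
\begin{proof}[Proof of Theorem \ref{thm:K}]
\emph{Step 1: comparison with the asymptotic system.} By \eqref{rough}, \eqref{mK}, \eqref{quad} and \eqref{hK}, the densities have $D_0$ norm $O(\eps_0)$. Take first $n=m_{\ks'}$ in the preceding subsection. Then \eqref{WK} holds by \eqref{pot}, with norm $O(\eps_0)$.

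By \eqref{ode}, $m_\ks$ satisfies the equation in \eqref{cont} with $\cJ_\ks=(Y_t)_\#(w_tf_0)$. From \eqref{push}, \eqref{wbd} and H\"older's inequality,
\[
\|\cJ_\ks(t)\|_{L^1\cap L^3}\les\int\Big(|x|\,\|f_0(x,\cdot)\|_{L^1\cap L^3}+\|B(x,\cdot)\|_{L^3}\|f_0(x,\cdot)\|_{L^{3/2}\cap L^\infty}\Big)dx\les\eps_0.
\]
So $\|\cJ_\ks\|_{C_0}\les\eps_0$ by \eqref{rough}. Put $m_{\ks,\infty}:=(Y_\infty)_\#f_0$. It is the weak limit of $m_\ks(t)$, so its norm in $L^1\cap L^\infty$ is $O(\eps_0)$. Continuity of translations of the kernel of $P_j$ in $L^p$, and dominated convergence, give $[m_\ks(t)-m_{\ks,\infty}]_j\to0$. For \eqref{VH}, the corresponding facts for $m_\hs$ follow from Lemma \ref{lem:global}, \eqref{cons} and \eqref{quad}.

Proposition \ref{prop:AD} therefore provides the solution $(\Theta_c,n_c)$ of \eqref{ADc}. By part (c),
\[
t^{-\alpha}V*(m_c-Jn_c)\in L^1((0,\infty);\A)
\]
for each component. For \eqref{VH}, Lemma \ref{lem:prof} now shows that $e^{i\Theta_\hs}g$ converges in $H^\sigma$ to some $h_\infty$, with $|h_\infty|^2=m_{\hs,\infty}$.

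\emph{Step 2: the limiting map preserves measure.} Now take $n=n_{\ks'}$, so that $\theta=\Theta_\ks$ and \eqref{WK} holds. The maps
\[
\Psi_t(x,v):=(Y_t,w_t)
\]
are measure-preserving bijections of $\R^6$. They converge, on a Borel set of full measure, to a map $\Psi_\infty$.

We use Cook's argument. For $\phi\in C_c^1(\R^6)$, \eqref{ode} gives
\[
\|\partial_t(\phi\circ\Psi_t)\|_{L^1}\les_\phi t^{-2}+\|b\|_{W^{1,\infty}}+\|\nabla W\|_{L^3},
\]
which is integrable on $(1,\infty)$. Hence $\phi\circ\Psi_t\to\phi\circ\Psi_\infty$ in $L^1$, and $\int\phi\circ\Psi_\infty=\int\phi$. Thus $\Psi_\infty$ preserves measure. By density,
\begin{equation}\label{comp}
\phi\circ\Psi_t\to\phi\circ\Psi_\infty\quad\text{in }L^q,\qquad\text{for all }\phi\in L^q,\quad1\leq q<\infty.
\end{equation}

\emph{Step 3: the limiting map is injective.} Suppose that two characteristics have the same image under $\Psi_\infty$, and let $\xi$ be their difference. Then $\dot\xi(t)\to0$. Put $K(t)=\sup_{\tau\geq t}|\dot\xi(\tau)|$, so that $|\xi(\tau)|\leq|\xi(t)|+\tau K(t)$ for $\tau\geq t$. Integrating \eqref{jac} from infinity and absorbing the term in $K$, we get
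\[
|\dot\xi(t)|\leq K(t)\les\eps_3\la t\ra^{-1-\alpha}|\xi(t)|.
\]
Hence $|\xi(t)|\simeq|\xi(0)|$ and $t\dot\xi(t)\to0$. The difference of the two corrected momenta is
\[
t\dot\xi-\xi+O\big(t^{-1}\|\nabla^2\Theta_\ks(t)\|_{L^\infty}|\xi|\big).
\]
It tends to zero by assumption. By \eqref{act1}, $t^{-1}\|\nabla^2\Theta_\ks(t)\|_{L^\infty}\les\|n\|_{D_t}\to0$. Therefore $\xi(t)\to0$. This forces $\xi(0)=\dot\xi(0)=0$.

\emph{Step 4: conclusion.} By the Lusin--Souslin theorem, the injective Borel map $\Psi_\infty$ has a Borel image and a Borel inverse. The image has full measure because $\Psi_\infty$ preserves measure. Put $f_\infty:=f_0\circ\Psi_\infty^{-1}$. Then $\int f_\infty\,dw=m_{\ks,\infty}$. The norm in \eqref{scatK} equals
\[
\|f_0-f_\infty\circ\Psi_t\|_{L^q}=\|f_\infty\circ\Psi_\infty-f_\infty\circ\Psi_t\|_{L^q},
\]
which tends to zero by \eqref{comp}.
\end{proof}

\begin{thebibliography}{99}

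\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{BD} C. Bardos and P. Degond, \emph{Global existence for the Vlasov--Poisson equation in 3 space variables with small initial data}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{2} (1985), 101--118.

\bibitem{Cav} K. Cavanagh, \emph{Modified scattering for semiclassical Bose--Fermi mixtures}, arXiv:2609.06143.

\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, American Mathematical Society, 2003.

\bibitem{GO} J. Ginibre and T. Ozawa, \emph{Long range scattering for nonlinear Schr\"odinger and Hartree equations in space dimension $n\geq2$}, Comm. Math. Phys. \textbf{151} (1993), 619--645.

\bibitem{GV00} J. Ginibre and G. Velo, \emph{Long range scattering and modified wave operators for some Hartree type equations}, I and II, arXiv:math/9807031 and arXiv:math/9903073.

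\bibitem{GV1} J. Ginibre and G. Velo, \emph{Modified wave operators without loss of regularity for some long range Hartree equations. I}, arXiv:1205.4943.

\bibitem{GV2} J. Ginibre and G. Velo, \emph{Modified wave operators without loss of regularity for some long range Hartree equations. II}, arXiv:1302.6760.

\bibitem{HN98} N. Hayashi and P. I. Naumkin, \emph{Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations}, Amer. J. Math. \textbf{120} (1998), 369--389.

\bibitem{HN01} N. Hayashi and P. I. Naumkin, \emph{Scattering theory and large time asymptotics of solutions to the Hartree type equations with a long range potential}, Hokkaido Math. J. \textbf{30} (2001), 137--161.

\bibitem{HP} Y. Hong and S. Pankavich, \emph{Modified scattering for the Vlasov--Riesz system with long-range interactions}, arXiv:2604.04256.

\bibitem{HK} W. Huang and H. Kwon, \emph{Scattering of the Vlasov--Riesz system in three dimensions}, preprint (2024).

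\bibitem{HX0} W. Huang and M. Xie, \emph{Long-time dynamics of Vlasov--Hartree systems across the Coulomb threshold}, arXiv:2608.04402.

\bibitem{HX} W. Huang and M. Xie, \emph{A common structure for modified scattering: Vlasov--Riesz, Hartree, and their coupling}, arXiv:2610.02643.

\bibitem{MVS} V. Moroz and J. Van Schaftingen, \emph{Groundstates of nonlinear Choquard equations: existence, qualitative properties and decay asymptotics}, J. Funct. Anal. \textbf{265} (2013), 153--184.

\bibitem{Nak1} K. Nakanishi, \emph{Modified wave operators for the Hartree equation with data, image and convergence in the same space}, Commun. Pure Appl. Anal. \textbf{1} (2002), 237--252.

\bibitem{Nak2} K. Nakanishi, \emph{Modified wave operators for the Hartree equation with data, image and convergence in the same space, II}, Ann. Henri Poincar\'e \textbf{3} (2002), 503--535.

\end{thebibliography}

\end{document}
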